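\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\C{{\mathcal C}}
\def\LL{{\mathcal L}}
\def\X{{\mathcal X}}
\def\HH{{\widehat H}}
\def\al{\alpha}
\def\ga{\gamma}
\def\ep{\varepsilon}
\def\Area{\operatorname{Area}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newenvironment{remarks}{\par\medskip\noindent{\bf Remarks.}}{\par\medskip}
\newenvironment{question}{\par\medskip\noindent{\bf Question:}}{\par\medskip}
\numberwithin{equation}{section}

\title{Dehn functions and contractible periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a closed manifold such that the Dehn function of $\pi_1(Q)$ has no exponential upper bound (for instance, such that the word problem is unsolvable). We prove that, for any proper Hamiltonian on $T^*Q$, almost every energy level enclosing a cycle of non-zero degree over $Q$ carries a contractible periodic orbit, and almost every level enclosing the zero section carries infinitely many. In particular, every Reeb flow on the cosphere bundle $S^*Q$ has infinitely many contractible periodic orbits. This extends a theorem of Gromov on closed geodesics. No convexity or non-degeneracy is assumed, and the exponential threshold is sharp.

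We also give, in each dimension $n\geq 4$, a closed aspherical manifold $Q$ such that every Reeb flow on $S^*Q$ has exponentially many periodic orbits in each free homotopy class, including the trivial one. Hence asphericity is not the borderline for the existence of contractible orbits on these energy levels, contrary to a suggestion of Barraud, Damian, Humili\`ere and Oancea.
\end{abstract}

\maketitle

\section{Introduction}

One of the oldest links between topology and dynamics is the theorem of Lyusternik and Fet, by which a closed Riemannian manifold that is not aspherical has a non-constant contractible closed geodesic. A good part of Hamiltonian dynamics on cotangent bundles has been devoted to finding out what remains of such statements when the kinetic energy is replaced by an arbitrary Hamiltonian.

Let $Q$ be a closed connected manifold and let $\pi:T^*Q\to Q$ be its cotangent bundle, with the canonical symplectic form $\omega_0$. We identify $Q$ with the zero section. A smooth Hamiltonian $K:T^*Q\to\R$ is called {\it proper} if it tends to $+\infty$ at infinity. Periodic orbits are allowed to be multiply covered, and two of them are {\it geometrically distinct} if their images are different. Since a single regular energy level may have no periodic orbit, one looks for results on almost every level, as in the theorems of Hofer--Zehnder \cite{HZ} and Struwe \cite{St} for $\R^{2n}$.

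Hofer and Viterbo \cite{HV} found periodic orbits near every hypersurface enclosing the zero section. By the work of Biran--Polterovich--Salamon \cite{BPS}, Weber \cite{Web} and Salom\~ao--Weber \cite{SW}, almost every such level has a periodic orbit in each non-trivial free homotopy class. Contractible orbits are more delicate. They were obtained by Albers, Frauenfelder and Oancea \cite{AFO} when the Hurewicz map on $\pi_2(Q)$ is non-zero, by Frauenfelder and Pajitnov \cite{FP} when $Q$ is rationally inessential, and by Asselle and Benedetti \cite{AB} for Tonelli Hamiltonians when $Q$ is not aspherical. Barraud, Damian, Humili\`ere and Oancea \cite{BDHO} treated general Hamiltonians on non-aspherical manifolds, for levels bounding domains of the following kind.

\begin{definition}
An open set $U\subset T^*Q$ is {\it essential} if there are a closed manifold $Z$ with $\dim Z=\dim Q$ and a map $\varphi:Z\to U$ such that $\pi\circ\varphi$ has non-zero degree. The degree is taken either modulo $2$ or, if $Z$ and $Q$ are oriented, in $\Z$.
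\end{definition}

For example, any neighborhood of the graph of a 1-form, closed or not, is essential. It is proved in \cite{BDHO} that if $Q$ is orientable and not aspherical, and the degree is $\pm1$, then almost every level near the boundary of a bounded domain $U$ as above carries a contractible periodic orbit. Other degrees are allowed there under stronger assumptions on the higher homotopy groups.

All these results on contractible orbits rely on the fact that the space of contractible loops is homotopically different from the space of constant loops. If $Q$ is aspherical, the inclusion of the latter in the former is a homotopy equivalence, so no choice of coefficients distinguishes them. Moreover, metrics of non-positive curvature have no contractible closed geodesics. In their contribution to the problem list \cite{Prob}, the authors of \cite{BDHO} therefore suggest asphericity as the borderline between existence and non-existence of contractible periodic orbits. This leads to the following:

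\begin{question}
Is non-asphericity necessary in the theorem of \cite{BDHO}? Or can the fundamental group alone force contractible periodic orbits for all Hamiltonians, and in particular for all Reeb flows on the cosphere bundle $S^*Q$?
\end{question}

For geodesic flows the fundamental group can do this. Gromov \cite{Gr1,Gr2} observed that if $\pi_1(Q)$ has unsolvable word problem, then every Riemannian metric has infinitely many contractible closed geodesics (see also \cite{Wei}), and Nabutovsky \cite{Na} found groups for which their number grows exponentially. These geodesics are local minima of the length. For a Hamiltonian which is not convex there is nothing to minimize, and we know of no published extension of these results to Reeb flows.

\begin{definition}
Let $G$ be a finitely presented group. The {\it area} of a word $w$ representing the identity is the least number of conjugates of relators and their inverses whose product is freely equal to $w$. The {\it Dehn function} $\delta_G(\ell)$ is the largest area of such a word of length at most $\ell$. We call it {\it superexponential} if
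$$ \limsup_{\ell\to\infty}\frac{\log\delta_G(\ell)}{\ell}=\infty. $$
\end{definition}

This property does not depend on the presentation. It holds if $G$ has unsolvable word problem, because a computable bound on $\delta_G$ solves the word problem. Our first theorem gives the conclusion of \cite{BDHO} with no assumption on the higher homotopy groups.

\begin{theorem}
\label{thmA}
Suppose that $\pi_1(Q)$ has superexponential Dehn function. Let $K:T^*Q\to\R$ be a proper Hamiltonian and $c_0$ a number such that $\{K<c_0\}$ is essential. Then $K^{-1}(c)$ carries a contractible periodic orbit for almost every $c>c_0$.
\end{theorem}

When the level encloses the zero section, we also get multiplicity.

\begin{theorem}
\label{thmB}
Suppose that $\pi_1(Q)$ has superexponential Dehn function and let $K:T^*Q\to\R$ be a proper Hamiltonian. Then, for almost every $c>\max_QK$, the level $K^{-1}(c)$ carries infinitely many geometrically distinct contractible periodic orbits.
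\end{theorem}

Let us state two consequences. The first is a form of the Weinstein conjecture and the second concerns exact magnetic fields.

\begin{corollary}
\label{cor1}
Suppose that $\pi_1(Q)$ has superexponential Dehn function. A hypersurface of contact type which bounds a bounded essential domain in $T^*Q$ has a closed characteristic that is contractible in $T^*Q$. Moreover, every Reeb flow on $S^*Q$, with its canonical contact structure, has infinitely many geometrically distinct periodic orbits that are contractible in $S^*Q$.
\end{corollary}

\begin{corollary}
\label{cor2}
Suppose that $\pi_1(Q)$ has superexponential Dehn function. Let $\theta$ be a 1-form on $Q$ and $K$ a proper Hamiltonian on $(T^*Q,\omega_0+\pi^*d\theta)$. Then $K^{-1}(c)$ carries a contractible periodic orbit for almost every $c>\max_QK$.
\end{corollary}

Next we consider the growth of the number of orbits. Given an energy level and a free homotopy class $\al$ of loops in $Q$, let $N_\al(T)\leq\infty$ be the number of geometrically distinct periodic orbits of period at most $T$ whose projection lies in $\al$.

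\begin{theorem}
\label{thmC}
Suppose that $G*\Z*\Z$ is a retract of $\pi_1(Q)$, where $G$ is a finitely presented group with superexponential Dehn function. Let $\al$ be any free homotopy class of loops in $Q$. Then, for every proper Hamiltonian $K$ and almost every $c>\max_QK$, the level $K^{-1}(c)$ satisfies
$$ \limsup_{T\to\infty}\frac1T\log N_\al(T)>0. $$
If moreover $\ell^{-1}\log\delta_G(\ell)\to\infty$, then every Reeb flow on $S^*Q$ satisfies
\begin{equation}
\label{growth}
\liminf_{T\to\infty}\frac1T\log N_\al(T)>0.
\end{equation}
\end{theorem}

These hypotheses are compatible with asphericity, and this answers the question above.

\begin{corollary}
\label{cor3}
For every $n\geq4$ there is a closed aspherical smooth $n$-manifold $Q$ for which the conclusions of Theorems \ref{thmA} and \ref{thmB} hold, and such that every Reeb flow on $S^*Q$ satisfies \eqref{growth} for every $\al$.
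\end{corollary}

\begin{remarks}
\begin{itemize}
\item The exponential threshold cannot be lowered. A closed 3-manifold modeled on the Sol metric $e^{2z}dx^2+e^{-2z}dy^2+dz^2$ has exponential Dehn function \cite{Ep}, and it has no contractible closed geodesic. Indeed, $e^{2z}\dot x$ and $e^{-2z}\dot y$ are first integrals on the universal cover. So along a closed geodesic there, $x$ and $y$ are constant, and then $z$ is affine, hence constant.

\item We make no claim about hypersurfaces bounding inessential domains. In particular, we do not address the conjecture of \cite{BDHO} on arbitrary hypersurfaces over non-aspherical manifolds.
\end{itemize}
\end{remarks}

The proofs start from Gromov's observation that a large Dehn function produces contractible loops $\ga$ which can only be contracted through much longer loops. To use such a loop without convexity, we work with a discrete action functional in the spirit of Chaperon \cite{Ch}. We give it a descending flow which never makes a loop longer than a fixed multiple of the speed of the Hamiltonian flow. For a Hamiltonian of moderate speed, $\ga$ then behaves as if it were not contractible, and a linking with the zero section as in \cite{HV} gives Theorems \ref{thmB} and \ref{thmC}.

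In Theorem \ref{thmA} there is no Lagrangian submanifold to link with, and we play two Hamiltonians against each other. If a slow Hamiltonian has no periodic orbit near $\ga$, in a suitable sense, then the disc of momenta over $\ga$ can be pushed to negative action. A much faster Hamiltonian sees the contraction of $\ga$. For it, the disc of momenta over a constant loop can therefore be moved to negative action as well. A mountain pass of Hofer--Zehnder type \cite{HZ}, placed along the essential cycle, then produces a periodic orbit. This last step is a finite dimensional counterpart of the first criterion in \cite{BDHO}.

\section{Proof of Theorem \ref{thmA}}

Fix a Riemannian metric on $Q$. Let $\LL_L$ be the space of $L$-Lipschitz maps $\R/\Z\to Q$ with the uniform topology. Each connected component of $\LL_L$ is closed, is invariant under time shifts and consists of freely homotopic loops. One component contains all the constant loops, and we call the others {\it non-trivial}.

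The proof has four steps. The first two will also be used in the next sections.

\subsection{Loops which are hard to contract.}

Let $\Gamma$ be a group with a finite presentation on a set of generators $A$. A {\it move} on a word in $A^{\pm1}$ is a cyclic permutation, or the insertion or deletion of a relator, of its inverse, or of a subword $yy^{-1}$ with $y\in A^{\pm1}$. Two words are {\it $L$-equivalent} if they are joined by moves through words of length at most $L$. The next lemma is the well known bound of the area by the free filling length \cite{Gr2,BR}.

\begin{lemma}
\label{area}
The areas of two $L$-equivalent words representing the identity differ by at most $(2|A|+1)^L$.
\end{lemma}

\begin{proof}
A move changes the area by at most one. A shortest sequence of moves visits no word twice, and there are at most $(2|A|+1)^L$ words of length at most $L$.
\end{proof}

Let $r:\pi_1(Q,q_*)\to\Gamma$ be a homomorphism. Fix $\ep>0$ with $10\ep$ less than the injectivity radius, and a finite $\ep$-dense set $F\subset Q$ containing $q_*$. Join $q_*$ to each point of $F$ by a path, constant in the case of $q_*$. If $x,y\in F$ and $d(x,y)\leq5\ep$, these paths and the minimal geodesic from $x$ to $y$ form a based loop. Choose a word $[x,y]$ representing its image under $r$.

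Given a Lipschitz loop $\ga$, take cyclically ordered times $t_1,\dots,t_k$, possibly repeated, which cut it into arcs of length at most $\ep$. Take also points $x_i\in F$ with $d(x_i,\ga(t_i))\leq2\ep$. We call the word
$$ [x_1,x_2][x_2,x_3]\cdots[x_k,x_1] $$
a {\it code of $\ga$ of size $k$}. It represents the conjugacy class of $r[\ga]$. If $\ga$ is based at $q_*$, $t_1=0$ and $x_1=q_*$, we call the code {\it based}, and it represents $r[\ga]$ itself.

\begin{lemma}
\label{codes}
There is a constant $C$ such that, if $\ga$ and $\ga'$ lie in the same component of $\LL_L$, then any codes of $\ga$ and $\ga'$, of sizes $k$ and $k'$, are $C(L+k+k')$-equivalent.
\end{lemma}

\begin{proof}
Adding a division point to a code replaces a subword $[x,y]$ by $[x,z][z,y]$, up to a cyclic permutation. These two words are equal in $\Gamma$, because the geodesic triangle $xzy$ lies in a ball of radius less than $10\ep$. There are only finitely many such replacements, so each can be done by moves which increase the length by at most a fixed constant. Two codes of the same loop, of sizes $k$ and $k'$, have a common refinement of size $k+k'$. Hence they are equivalent through words of length at most a constant times $k+k'$.

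Now $\ga$ and $\ga'$ are joined by a finite sequence in $\LL_L$ whose consecutive terms are $\ep$-close. Two consecutive terms share a code of size $\lceil L/\ep\rceil$: take equally spaced times, and points $x_i$ within $\ep$ of the first loop. The lemma follows.
\end{proof}

Suppose now that $r$ has a right inverse $\iota:\Gamma\to\pi_1(Q,q_*)$. For each letter $y$ fix a smooth based loop in the class $\iota(y)$ and a based code of it. For a non-empty word $v$, let $\ga_v$ be the corresponding concatenation of loops, parametrized with constant speed. Its class is $\iota(v)$. By concatenating the codes we see that, for some constant $C$,
\begin{equation}
\label{wordloop}
\begin{gathered}
\ga_v\in\LL_{C|v|},\text{ and }\ga_v\text{ has a based code of size at most }C|v|\\
\text{which is $C|v|$-equivalent to $v$ without cyclic permutations.}
\end{gathered}
\end{equation}

\begin{proposition}
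\label{hard}
Suppose that $\pi_1(Q)$ has superexponential Dehn function. Then there are numbers $\ell_k\geq1$ and $L_k$ with $L_k/\ell_k\to\infty$, and contractible loops $\ga_k\in\LL_{\ell_k}$, with the following property. Let $\C_k$ be the component of $\ga_k$ in $\LL_{3L_k}$. Given any contractible Lipschitz loop $\beta$, for $k$ large $\C_k$ contains no iterate of $\beta$. In particular, $\C_k$ is non-trivial for $k$ large.
\end{proposition}

\begin{proof}
Take $\Gamma=\pi_1(Q,q_*)$ and $r=\iota=\mathrm{id}$. There are words $w_k$ representing the identity with $|w_k|^{-1}\log\Area(w_k)\to\infty$. Put $\ga_k=\ga_{w_k}$ and $\ell_k=C|w_k|$, with $C\geq1$ as in \eqref{wordloop}. Let $L_k$ be the geometric mean of $\ell_k$ and $\log\Area(w_k)$. Then $L_k/\ell_k\to\infty$ and $L_k^{-1}\log\Area(w_k)\to\infty$.

Fix a code $u$ of $\beta$ and suppose that the $j$-th iterate of $\beta$ lies in $\C_k$. If $\beta$ is constant we can take $j=1$. Otherwise $j\leq3L_k/\mathrm{length}(\beta)$. The word $u^j$ is a code of this iterate, of size $O(L_k)$ and area $O(L_k)$. By Lemma \ref{codes} and \eqref{wordloop}, it is $O(L_k)$-equivalent to $w_k$. Lemma \ref{area} then gives $\log\Area(w_k)=O(L_k)$, which is false for $k$ large.
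\end{proof}

\subsection{A discrete action functional.}

Let $H\geq0$ be a smooth function on $T^*Q$, equal to a constant $m$ outside a compact subset of $\{|p|<R\}$. Let $\ell\geq1$ and $L$ be numbers such that
\begin{equation}
\label{data}
|\partial_pH|\leq L,\qquad \ell+1\leq L,\qquad m>(R+1)(\ell+1).
\end{equation}
Fix a smooth convex function $g$, depending only on $R$, with $g=0$ on $[0,R]$ and $g'=1$ on $[R+1,\infty)$. Then $g(s)\geq s-R-1$ and $sg'(s)-g(s)\leq R+1$. Define
$$ \HH(q,p)=H(q,p)+(\ell+1)g(|p|). $$
We still have $|\partial_p\HH|\leq L$.

Let $M$ be a large integer and $h=1/M$. Consider the manifold
$$ \X_L=\big\{x=(x_j)_{j\in\Z/M}\in(T^*Q)^M;\ d(q_j,q_{j+1})<3Lh\ \text{ for all }j\big\}, $$
where $x_j=(q_j,p_j)$. It is a vector bundle over an open subset of $Q^M$, with norm $|p|^2=\sum|p_j|^2$. Write $v(q,q')=\exp_q^{-1}(q')$ and define $\A:\X_L\to\R$ by
$$ \A(x)=\sum_j\langle p_j,v(q_j,q_{j+1})\rangle-h\sum_j\HH(x_j). $$
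The {\it polygon} of $x$ is the loop which follows the minimal geodesic from $q_j$ to $q_{j+1}$ during the time $[jh,(j+1)h]$. This defines a continuous map $\X_L\to\LL_{3L}$.

Given $\ga\in\LL_\ell$, let $B(\ga)$ be the closed ball of radius $\rho$ in the fiber of $\X_L$ over $(\ga(jh))_j$, where $\rho>M(R+1)(\ell+1)$. On this fiber,
\begin{equation}
\label{fiber}
\A\leq h\sum_j\big(\ell|p_j|-(\ell+1)(|p_j|-R-1)\big)\leq(R+1)(\ell+1)-h|p|.
\end{equation}
Hence $\A<0$ on $\partial B(\ga)$ and on the rest of the fiber outside $B(\ga)$. The polygon of the points of $B(\ga)$ is joined to $\ga$ by a path in $\LL_\ell$: at time $s\in[0,1]$, replace each arc $\ga|_{[jh,(j+s)h]}$ by the minimal geodesic with the same endpoints.

\begin{lemma}
\label{flow}
There is $R'>0$ such that, for every large $M$, there is a flow $\eta^t$ on $\X_L$, $t\geq0$, which does not increase $\A$ and has the following property. Let $Y\subset\X_L$ be compact, let $a\geq0$, and suppose that $\max_{\eta^t(Y)}\A\geq a$ for all $t$. Then the closure of the trajectory of some point of $Y$ contains a critical point $x$ of $\A$ with
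\begin{equation}
\label{bounds}
\A(x)\geq a,\qquad \min_j|p_j|\leq R,\qquad \max_j|p_j|\leq R'.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nabla^v$ and $\nabla^h$ be the vertical and horizontal gradients for the Levi-Civita connection. Take a smooth function $\chi:Q^M\to[0,1]$, compactly supported in the base of $\X_L$, which equals $1$ where $d(q_j,q_{j+1})\leq2Lh$ for all $j$. Put
$$ W=(1+|p|^2)|\nabla^v\A|^2+\chi\,|\nabla^h\A|^2 $$
and let $\eta^t$ be the flow of
$$ -\frac{(1+|p|^2)\nabla^v\A+\chi\,\nabla^h\A}{1+W}. $$
Along a trajectory, the base point either is constant or stays in the support of $\chi$. The vertical speed is at most $(1+|p|^2)^{1/2}$. So the flow is defined for all $t\geq0$, and the derivative of $\A$ along it is $-W/(1+W)$.

The sets $\{x\in Y;\ \A(\eta^tx)\geq a\}$ are compact, nested and non-empty. Thus some trajectory stays in $\{\A\geq a\}$, and it contains a sequence along which $W\to0$. We show that this sequence is precompact. Since
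$$ \partial_{p_j}\A=v(q_j,q_{j+1})-h\,\partial_p\HH(x_j) $$
tends to zero, eventually $d(q_j,q_{j+1})\leq2Lh$ for all $j$. Then $\chi=1$, and so $\nabla^h\A\to0$. Next, we have the identity
\begin{equation}
\label{euler}
\A=\langle p,\nabla^v\A\rangle+h\sum_j\big(\langle p_j,\partial_p\HH(x_j)\rangle-\HH(x_j)\big).
\end{equation}
The first term on the right tends to zero. If $|p_j|\geq R$ for all $j$, the second is at most $(R+1)(\ell+1)-m<0$. As $\A\geq0$, eventually $\min_j|p_j|\leq R$.

Finally, up to errors $O(d(q,q'))$, the derivative of $v(q,q')$ in $q'$ is the parallel transport, and its covariant derivative in $q$ is minus the identity. Also $\nabla^h\HH=\nabla^hH$ is bounded. The $j$-th component of $\nabla^h\A$ therefore gives
$$ |p_j|-|p_{j-1}|\leq Ch(1+|p_{j-1}|+|p_j|)+|\nabla^h\A|, $$
with $C$ independent of $M$. If $Ch\leq1/2$ and $|\nabla^h\A|\leq h$, it follows that $1+|p_j|\leq(1+C'h)(1+|p_{j-1}|)$, with $C'$ independent of $M$. Going once around $\Z/M$ we obtain $|p_j|\leq R':=e^{C'}(1+R)$ for all $j$. So a subsequence converges, and its limit is a critical point satisfying \eqref{bounds}.
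\end{proof}

\begin{lemma}
\label{limit}
Suppose that, for each $M$ in a sequence tending to infinity, we are given a critical point of $\A$ satisfying \eqref{bounds} with $a=0$. Then a subsequence of their polygons converges uniformly to the projection of a 1-periodic orbit $y$ of $H$. If all these critical points have $\A>0$, and the first and second derivatives of $H$ vanish on $H^{-1}(0)$, then $y$ is not constant.
\end{lemma}

\begin{proof}
We compute in the canonical coordinates given by a finite atlas of $Q$. The constants below do not depend on $M$, by \eqref{bounds}. The critical point equations are
\begin{align*}
v(q_j,q_{j+1})&=h\,\partial_p\HH(x_j),\\
p_{j-1}\,\partial_{q'}v(q_{j-1},q_j)+p_j\,\partial_qv(q_j,q_{j+1})&=h\,\partial_q\HH(x_j).
\end{align*}
We have $v(q,q')=q'-q+E(q,q'-q)$, where $E$ is smooth and $E(q,\Delta)=O(|\Delta|^2)$. Hence $\partial_qv+\partial_{q'}v=O(|q'-q|^2)$. Define
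$$ y_j=\big(q_j,\ p_{j-1}\,\partial_{q'}v(q_{j-1},q_j)\big)\in T^*Q, $$
which does not depend on the chart. Let $X=(\partial_p\HH,-\partial_q\HH)$. The equations imply
\begin{equation}
\label{scheme}
\begin{aligned}
y_{j+1}-y_j&=hX(x_j)+O\big(h^2|X(x_j)|\big),\\
y_{j+1}-x_j&=O\big(h|X(x_j)|\big).
\end{aligned}
\end{equation}
By the Arzel\`a--Ascoli theorem there is a 1-periodic orbit $y$ of $X$ such that, along a subsequence, $\max_jd(x_j,y(jh))\to0$. This orbit meets $\{|p|\leq R\}$. That set is invariant, and on it $X$ is the Hamiltonian vector field of $H$. This proves the first assertion.

Under the additional hypotheses, suppose that $y$ is a constant $z$. By \eqref{euler} the critical values converge to $-H(z)$, so $H(z)=0$. Then $z$ has a convex coordinate neighborhood on which $|DX|\leq1/8$, and for $M$ large it contains all the $x_j$ and $y_j$. Let $\mu=\max_j|X(x_j)|$. By \eqref{scheme}, $|x_i-x_j|\leq2\mu$ for all $i,j$ when $M$ is large. Thus $|X(x_i)-X(x_j)|\leq\mu/4$, and so
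$$ \Big|h\sum_jX(x_j)\Big|\geq\frac34\,\mu. $$
On the other hand, summing the first line of \eqref{scheme} over $\Z/M$ shows that the left hand side is $O(h\mu)$. Hence $\mu=0$ for $M$ large. Then \eqref{euler} gives $\A\leq0$, a contradiction.
\end{proof}

\subsection{Comparison of a slow and a fast Hamiltonian.}

\begin{proposition}
\label{two}
For $i=0,1$, let $(H_i,\ell_i,L_i)$ satisfy the assumptions of the previous step with the same $R$, and suppose that $H_0\leq H_1$, $\ell_0\leq\ell_1$ and $L_0\leq L_1$. Assume that $H_1$ vanishes on an essential open set $U$, and that its first and second derivatives vanish on $H_1^{-1}(0)$. Let $\ga\in\LL_{\ell_0}$ be joined to a constant loop by a path in $\LL_{\ell_1}$, and let $\C$ be the component of $\ga$ in $\LL_{3L_0}$. Then at least one of the following holds:
\begin{itemize}
\item $H_0$ has a 1-periodic orbit whose projection lies in $\C$;
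\item $H_1$ has a non-constant contractible 1-periodic orbit.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that the first alternative fails. Let $\A_i$ and $\eta_i^t$ be the functionals and the flows given by $(H_i,\ell_i,L_i)$, for the same large $M$. We use the same radius $\rho>M(R+1)(\ell_1+1)$ for all the balls. Note that $\X_{L_0}\subset\X_{L_1}$ and that $\A_1\leq\A_0$ on $\X_{L_0}$.

\medskip
\noindent{\bf A homotopy of discs.}
The closure of an $\eta_0$-trajectory starting in $B(\ga)$ is connected, so all its polygons lie in $\C$. Since $\C$ is closed, Lemmas \ref{flow} and \ref{limit} show that for every large $M$ there is a time $T$ such that $\A_0<0$ on $\eta_0^T(B(\ga))$.

Now follow the balls $B(\cdot)$ along the given path, from a constant loop $q^0$ to $\ga$, and then apply $\eta_0^t$ for $0\leq t\leq T$. Trivializing the bundle along the path, we get a homotopy of maps $b_s:B\to\X_{L_1}$, $s\in[0,1]$, from a closed ball $B$, such that
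\begin{equation}
\label{homotopy}
\begin{gathered}
\A_1\leq0\ \text{ on }b_0(B)=B(q^0),\\
\A_1<0\ \text{ on }b_1(B)\text{ and on every }b_s(\partial B).
\end{gathered}
\end{equation}
Here the first inequality holds because $\HH_1\geq0$.

\medskip
\noindent{\bf The mountain range.}
Let $\varphi=(\bar q,\bar p):Z\to U$ be as in the definition of an essential set. We may assume that it is smooth. For $\ep_1>0$ consider the disc bundle over $Z$ given by
$$ D=\Big\{(z,\xi);\ \xi=(\xi_j)\in(T_{\bar q(z)}Q)^M,\ \sum_j\xi_j=0,\ |\xi|\leq\ep_1\Big\}. $$
It has dimension $M\dim Q$, as does $B$. Put $\Delta_j=\xi_{j+1}-\xi_j$. For $\lambda>0$, define $\Phi:D\to\X_{L_1}$ by letting the $j$-th component of $\Phi(z,\xi)$ be the point with coordinates
$$ \big(\xi_j,\ \bar p(z)+\lambda\Delta_j\big) $$
in the cotangent chart induced by normal coordinates at $\bar q(z)$.

Given $\lambda$, for $\ep_1$ small all these points lie in $U$, where $\HH_1=0$. Since $\sum\Delta_j=0$, we then have
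$$ \A_1(\Phi(z,\xi))=\sum_j\big\langle\bar p(z)+\lambda\Delta_j,\ \Delta_j+O(|\Delta_j|^2)\big\rangle\geq(\lambda-C)\sum_j|\Delta_j|^2. $$
The constant $C$ does not depend on $\lambda$, because $U$ is bounded. Fix $\lambda>C$, and then $\ep_1$. The $\Delta_j$ all vanish only if $\xi=0$, so for some $a>0$,
\begin{equation}
\label{range}
\A_1\geq0\ \text{ on }\Phi(D),\qquad \A_1\geq a\ \text{ on }\Phi(\partial D).
\end{equation}

By \eqref{fiber} and \eqref{range}, $\Phi(D)$ meets the fiber over $(q^0,\dots,q^0)$ only in the interior of $B(q^0)$. Thus the intersection number of $b_0$ and $\Phi$ is, up to sign, the degree over this point of the map
$$ D\to Q^M,\qquad (z,\xi)\mapsto(\exp_{\bar q(z)}\xi_j)_j. $$
This map is the bundle map over $\bar q:Z\to Q$ from $D$ to the normal disc bundle of the diagonal, followed by a tubular neighborhood embedding. Its degree is that of $\bar q$, which is not zero. We count modulo $2$ or with signs according to the type of degree. In the second case $Q$ and $Z$ are oriented, and so are $D$ and $\X_{L_1}$.

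\medskip
\noindent{\bf The critical point.}
Let $Y=\bigcup_sb_s(B)$ and suppose that $\A_1<a$ on $\eta_1^{t_0}(Y)$ for some $t_0$. Deform $b_0$ first through the maps $\eta_1^t\circ b_0$, $0\leq t\leq t_0$, and then through the maps $\eta_1^{t_0}\circ b_s$, $0\leq s\leq1$. By \eqref{homotopy} and \eqref{range}, during this deformation $B$ avoids $\Phi(\partial D)$ and $\partial B$ avoids $\Phi(D)$. So the intersection number with $\Phi$ does not change. But the last map lies in $\{\A_1<0\}$ and misses $\Phi(D)$, a contradiction.

Consequently, for every large $M$, Lemma \ref{flow} gives a critical point of $\A_1$ with positive value. It lies in the component of $\X_{L_1}$ that contains $B(q^0)$, so its polygon is contractible. By Lemma \ref{limit}, the second alternative holds.
\end{proof}

\subsection{Choice of the two Hamiltonians.}

\begin{proof}[Proof of Theorem \ref{thmA}]
The critical values of $K$ form a closed set of measure zero. It is thus enough to consider a compact interval $I\subset(c_0,\infty)$ of regular values. Choose $R$ and $\kappa\geq1$ such that $\{K\leq\max I\}\subset\{|p|<R\}$ and $|\partial_pK|\leq\kappa$ on $K^{-1}(I)$.

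For $\tau>0$, let $P_\tau$ be the set of $c\in I$ such that $K^{-1}(c)$ has a contractible periodic orbit of period at most $\tau$. Periods are bounded away from zero on $K^{-1}(I)$, so $P_\tau$ is closed. Suppose that $I\setminus\bigcup_\tau P_\tau$ has positive measure. Split $I$ into a lower interval $I_1$ and an upper interval $I_0$, each meeting this set in measure greater than some $\sigma>0$. Put
$$ \Lambda=2+3\kappa(R+1)/\sigma. $$

By Proposition \ref{hard}, there are $\ell_0\geq1$ and a contractible loop $\ga\in\LL_{\ell_0}$ whose component $\C$ in $\LL_{3\Lambda\ell_0}$ is non-trivial. A Lipschitz null-homotopy of $\ga$ is a path in $\LL_{\ell_1}$ for some $\ell_1\geq\ell_0$. For $i=0,1$, set
$$ L_i=\Lambda\ell_i,\qquad \tau_i=3(R+1)\ell_i/\sigma. $$
The open set $\operatorname{int}I_i\setminus P_{\tau_i}$ has measure greater than $\sigma$. So there is a smooth function $f_i:\R\to\R$, increasing from $0$ to $\sigma\tau_i$, such that $0\leq f_i'\leq\tau_i$ and $f_i'$ is supported in this open set.

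Let $H_i=f_i\circ K$. Then $|\partial_pH_i|\leq\kappa\tau_i\leq L_i$ and $\max H_i=3(R+1)\ell_i$, so \eqref{data} holds. We have $H_0\leq H_1$, because $f_1$ reaches its maximum before $f_0$ becomes positive. The function $H_1$ vanishes on $\{K<c_0\}$. All its derivatives vanish on $H_1^{-1}(0)$, because $f_1^{-1}(0)$ is a half-line.

Proposition \ref{two} therefore applies. The loops in $\C$ are contractible and non-constant, so in both alternatives some $H_i$ has a non-constant contractible 1-periodic orbit. It lies on a level $K^{-1}(c)$ with $f_i'(c)>0$, and it is a reparametrized periodic orbit of $K$ of period $f_i'(c)\leq\tau_i$. Hence $c\in P_{\tau_i}$, which contradicts the choice of $f_i$.
\end{proof}

\section{Proof of Theorem \ref{thmB}}

If the Hamiltonian vanishes on the zero section, the first alternative of Proposition \ref{two} always holds. It is this control on the component that gives multiplicity.

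\begin{proposition}
\label{one}
Let $(H,\ell,L)$ be as in \eqref{data} and suppose that $H=0$ on $Q$. Let $\C$ be a component of $\LL_{3L}$ which meets $\LL_\ell$. Then $H$ has a 1-periodic orbit whose projection lies in $\C$.
\end{proposition}

\begin{proof}
Take $\ga\in\C\cap\LL_\ell$. On the zero section of the bundle $\X_L$ we have $\A=0$, while $\A<0$ on $\eta^t(\partial B(\ga))$ for all $t$. So the intersection number modulo $2$ of $\eta^t(B(\ga))$ with this zero section does not depend on $t$, and it equals $1$. Hence the maximum of $\A$ on $\eta^t(B(\ga))$ is non-negative for all $t$. For every large $M$, Lemma \ref{flow} gives a critical point whose polygon lies in $\C$. Since $\C$ is closed, the result follows from Lemma \ref{limit}.
\end{proof}

We say that a periodic orbit $x$ of $K$, of period $T$, {\it represents} $\C$ if the loop $t\mapsto\pi(x(Tt))$ lies in $\C$.

\begin{proposition}
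\label{measure}
Let $I\subset(\max_QK,\infty)$ be a compact interval of regular values of a proper Hamiltonian $K$. There is a constant $C_I$ with the following property. Let $\ell\geq1$ and $L\geq2\ell$, and let $\C$ be a non-trivial component of $\LL_{3L}$ which meets $\LL_\ell$. Then there is a closed set $P(\C)\subset I$ with
$$ |I\setminus P(\C)|\leq C_I\,\ell/L $$
such that, for each $c\in P(\C)$, the level $K^{-1}(c)$ has a periodic orbit of period at most $L$ representing $\C$.
\end{proposition}

\begin{proof}
Choose $R$ and $\kappa\geq1$ as in the proof of Theorem \ref{thmA}. Put $\tau=L/\kappa$ and $C_I=2\kappa(R+1)$. Let $P(\C)$ be the set of $c\in I$ for which $\C$ is represented by a periodic orbit on $K^{-1}(c)$ of period at most $\tau$. This set is closed.

If $|I\setminus P(\C)|>2(R+1)\ell/\tau$, there is a smooth function $f$, increasing from $0$ to some $m>2(R+1)\ell$, such that $0\leq f'\leq\tau$ and $f'$ is supported in $\operatorname{int}I\setminus P(\C)$. By Proposition \ref{one}, $f\circ K$ has a 1-periodic orbit with projection in $\C$. This orbit is not constant, so it lies on a level $K^{-1}(c)$ with $0<f'(c)\leq\tau$. But then $c\in P(\C)$, a contradiction.
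\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix $I$ as in Proposition \ref{measure} and let $\C_k$ be given by Proposition \ref{hard}. Then $|I\setminus P(\C_k)|\to0$. By Fatou's lemma, almost every $c\in I$ belongs to $P(\C_k)$ for infinitely many $k$.

Suppose that such a level has only finitely many geometrically distinct contractible periodic orbits. The contractible covers of a simple periodic orbit are the iterates of the shortest of them. So there are finitely many contractible smooth loops $\beta_1,\dots,\beta_N$ such that the projection of every contractible periodic orbit on the level, rescaled to period one, is an iterate of some $\beta_i$ up to a time shift. Then infinitely many $\C_k$ contain an iterate of one of the $\beta_i$, contradicting Proposition \ref{hard}.
\end{proof}

\section{Proof of Theorem \ref{thmC}}

We need exponentially many components. They are obtained by placing two copies of one hard word at different relative positions in a free product. The next lemma shows that moves through short words remember this position.

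Let $\Gamma=\Gamma_0*\langle t\rangle$, presented by adding a generator $t$ to a finite presentation of $\Gamma_0$ on a set $A_0$. Let $v=y_1\cdots y_k$ be a word representing $x\in\Gamma$. For a double coset $O\in\langle x\rangle\backslash\Gamma/\Gamma_0$, let $v_O$ be the word formed, in their order, by the letters $y_i\in A_0^{\pm1}$ whose prefix $y_1\cdots y_{i-1}$ represents an element of $O$.

\begin{lemma}
\label{extract}
If $v'$ is $L$-equivalent to $v$, then there is $z\in\Gamma$ such that $v'$ represents $zxz^{-1}$ and, for every $O$, the words $v_O$ and $v'_{zO}$ are $L$-equivalent in the presentation of $\Gamma_0$.
\end{lemma}

\begin{proof}
It is enough to consider one move. For an insertion or a deletion take $z=1$. The prefixes of the other letters do not change as elements of $\Gamma$. If the subword is $tt^{-1}$ or $t^{-1}t$, no $v_O$ changes. Otherwise the prefixes of all its letters lie in one coset of $\Gamma_0$, so one $v_O$ changes by the same move and the others do not change.

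For the cyclic permutation $v'=y_2\cdots y_ky_1$ take $z=y_1^{-1}$. The prefixes of $y_2,\dots,y_k$ are multiplied on the left by $z$, and that of $y_1$ changes from $1$ to $zx$. So $v'_{zO}$ is a cyclic permutation of $v_O$.
\end{proof}

\begin{proposition}
\label{many}
Under the hypotheses of Theorem \ref{thmC}, there is a constant $C\geq1$ with the following property. If $\ell$ is a positive integer, $L\geq C\ell$ and $\delta_G(\ell)>e^{CL}$, then the loops of class $\al$ in $\LL_{C\ell}$ meet at least $2^\ell/C$ components of $\LL_L$.
\end{proposition}

\begin{proof}
Write $G_1=G*\langle s\rangle$ and $\Gamma=G_1*\langle t\rangle$, presented by adding $s$ and $t$ to a presentation of $G$. Let $r:\pi_1(Q,q_*)\to\Gamma$ be the retraction and $\iota$ its right inverse. Fix a smooth based loop $\ga_\al$ in the class $\al$ and a based code $u$ of it. Let $x\in\Gamma$ be the element represented by $u$.

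There are infinitely many double cosets in $\langle x\rangle\backslash\Gamma/G_1$. To see this, kill $G$ and pass to the free group on $s$ and $t$. There, the double cosets correspond to the components of the union of the $s$-edges in a covering of the figure eight with cyclic fundamental group. Such a covering has at most one cycle, so it contains a full branch of the 4-valent tree, and there are infinitely many components. We can therefore fix a word $b$ such that $O=\langle x\rangle bG_1$ contains no prefix of $u$.

By Lemma \ref{codes} and \eqref{wordloop}, there is a constant $C_1$ such that the following holds for words $v,v'$ of length at most $8\ell$. The loop $\ga_\al*\ga_{bvb^{-1}}$, parametrized with constant speed, lies in $\LL_{C_1\ell}$. Moreover, if $L\geq C_1\ell$ and the loops so obtained from $v$ and $v'$ lie in the same component of $\LL_L$, then $ubvb^{-1}$ and $ubv'b^{-1}$ are $L'$-equivalent, where $L'=C_1L$.

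If $C$ is large, Lemma \ref{area} and the hypothesis give a word $w$ in the generators of $G$, with $|w|\leq\ell$, which represents the identity but is not $L'$-equivalent to the empty word. Let $a$ be a generator of $G$ with $a\neq1$. For $e\in\{0,1\}^\ell$ put
$$ g_e=s\,a^{e_1}s\,a^{e_2}\cdots s\,a^{e_\ell}s,\qquad v_e=w\,g_e\,w\,g_e^{-1}. $$
The word $v_e$ has length at most $8\ell$ and represents the identity. Hence the loop $\ga_\al*\ga_{bv_eb^{-1}}$ has class $\al$.

We first apply Lemma \ref{extract} to $G_1=G*\langle s\rangle$. The word extracted from $v_e$ is $w$ at the two cosets $G$ and $g_eG$. At every other coset it is empty or $aa^{-1}$. So $v_e$ is not $L'$-equivalent to the empty word. If $v_e$ and $v_{e'}$ are $L'$-equivalent, then some $z\in G_1$ takes $\{G,g_eG\}$ to $\{G,g_{e'}G\}$. Comparing the exponent sums in $s$, we get $zG=G$ and $zg_eG=g_{e'}G$. Thus $g_{e'}\in Gg_eG$, and $e=e'$ by the normal form in a free product.

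Next we apply the lemma to $\Gamma=G_1*\langle t\rangle$. By the choice of $b$, the word extracted from $ubv_eb^{-1}$ at $O$ has the form $b'v_eb'^{-1}$, and so it is $L'$-equivalent to $v_e$. On the other hand, at most $N=|u|+|b|+1$ of the words extracted from $ubv_eb^{-1}$ are non-empty. If $ubv_{e'}b^{-1}$ is $L'$-equivalent to $ubv_eb^{-1}$, then $v_{e'}$ is $L'$-equivalent to one of these $N$ words. For a given $e$, this happens for at most $N$ values of $e'$. Hence our $2^\ell$ loops meet at least $2^\ell/N$ components of $\LL_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Fix $I$ as in Proposition \ref{measure}, let $C$ be as in Proposition \ref{many}, and fix $\Lambda\geq2$. Let $\ell$ run through a sequence of integers along which $\ell^{-1}\log\delta_G(\ell)\to\infty$, and put $T=\Lambda C\ell$. For $\ell$ large, Proposition \ref{many} gives a finite family of at least $2^\ell/C-1$ non-trivial components of $\LL_{3T}$, of class $\al$, which meet $\LL_{C\ell}$. By Proposition \ref{measure}, each of them satisfies $|I\setminus P(\C)|\leq C_I/\Lambda$.

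Call $c\in I$ {\it good for $\ell$} if $c\in P(\C)$ for at least half of these components. By Markov's inequality, the values that are not good have measure at most $2C_I/\Lambda$. By Fatou's lemma, outside a set of measure at most $2C_I/\Lambda$, every $c\in I$ is good for infinitely many $\ell$.

Let $T_0>0$ be a lower bound for the periods on $K^{-1}(I)$. A simple periodic orbit has at most $T/T_0$ covers of period at most $T$, and each of them represents at most one component. Hence, on a level which is good for $\ell$,
\begin{equation}
\label{count}
N_\al(\Lambda C\ell)\geq\frac{T_0}{2\Lambda C\ell}\Big(\frac{2^\ell}{C}-1\Big).
\end{equation}
Since $\Lambda$ is arbitrary, this proves the first assertion.

A Reeb flow on $S^*Q$ is the Hamiltonian flow on $K^{-1}(1)$ of a function $K$ which is positive and fiberwise homogeneous of degree one away from the zero section. We modify $K$ inside $\{K<1/2\}$ to make it smooth, and take $I=[1,2]$. Fiberwise scaling conjugates the flows on the levels in $I$, preserving periods and projections. For $\Lambda>2C_I$ some level in $I$ is good for $\ell$, so \eqref{count} holds on $K^{-1}(1)$. If $\ell^{-1}\log\delta_G(\ell)\to\infty$, this is true for all large integers $\ell$. As $N_\al$ is non-decreasing, \eqref{growth} follows.
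\end{proof}

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\Sigma=\partial U$ be of contact type. Choose a proper Hamiltonian $K$ with $U=\{K<0\}$ whose levels near $\Sigma$ are regular and are swept out by the flow of a transverse Liouville vector field. These levels have conjugate characteristic foliations. Since $U$ is essential, Theorem \ref{thmA} gives a contractible closed characteristic on some of them, and hence on $\Sigma$.

For a Reeb flow on $S^*Q$, apply Theorem \ref{thmB} to the homogeneous Hamiltonian used at the end of the previous section. Since circles and surfaces have at most quadratic Dehn function, $\dim Q\geq3$. So $\pi_1(S^*Q)\to\pi_1(Q)$ is an isomorphism, and the orbits are contractible in $S^*Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
A fiberwise translation identifies $\omega_0+\pi^*d\theta$ with $\omega_0$ and sends the zero section to the graph of $\pm\theta$. Every open set containing this graph is essential. So Theorem \ref{thmA} applies for each $c_0>\max_QK$.
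\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Consider the group
$$ G=\langle a,b,c\ |\ b^{-1}ab=a^2,\ c^{-1}bc=b^2\rangle. $$
Its Dehn function is doubly exponential \cite{Ge} (see also \cite{DR}). In particular, there is $\nu>0$ such that $\delta_G(\ell)\geq2^{2^{\nu\ell}}$ for all large $\ell$. The presentation complex is aspherical, since it is obtained from a circle by two HNN extensions over infinite cyclic subgroups. Let $X$ be the wedge of this complex with two circles. It is a finite aspherical 2-complex with $\pi_1(X)=G*\Z*\Z$.

For $n\geq4$, attaching handles of index one and two to an $n$-ball gives a compact smooth $n$-manifold homotopy equivalent to $X$. By Davis's reflection group trick (\cite{Da1} and \cite[Section 11.1]{Da2}), every compact aspherical smooth $n$-manifold with boundary is a retract of a closed aspherical smooth $n$-manifold. Let $Q$ be the manifold so obtained. Then $G*\Z*\Z$ is a retract of $\pi_1(Q)$, and both parts of Theorem \ref{thmC} apply.

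Finally, $G$ is also a retract of $\pi_1(Q)$. The inclusion increases the lengths of words by at most a constant factor, and the retraction increases their areas by at most a constant factor. So $\pi_1(Q)$ has superexponential Dehn function, and Theorems \ref{thmA} and \ref{thmB} apply as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Prob} B. Albach, J.-F. Barraud, M. Bialy et al., {\em Open problems in billiards and quantitative symplectic geometry}, arXiv:2602.12896.

\bibitem{AFO} P. Albers, U. Frauenfelder, A. Oancea, {\em Local systems on the free loop space and finiteness of the Hofer--Zehnder capacity}, Math. Ann. {\bf 367} (2017), 1403--1428.

\bibitem{AB} L. Asselle, G. Benedetti, {\em The Lusternik--Fet theorem for autonomous Tonelli Hamiltonian systems on twisted cotangent bundles}, J. Topol. Anal. {\bf 8} (2016), 545--570.

\bibitem{BDHO} J.-F. Barraud, M. Damian, V. Humili\`ere, A. Oancea, {\em Floer homology with DG coefficients. Applications to cotangent bundles}, arXiv:2404.07953.

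\bibitem{BPS} P. Biran, L. Polterovich, D. Salamon, {\em Propagation in Hamiltonian dynamics and relative symplectic homology}, Duke Math. J. {\bf 119} (2003), 65--118.

\bibitem{BR} M. Bridson, T. Riley, {\em Free and fragmenting filling length}, J. Algebra {\bf 307} (2007), 171--190.

\bibitem{Ch} M. Chaperon, {\em Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les syst\`emes hamiltoniens}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 298} (1984), 293--296.

\bibitem{Da1} M. Davis, {\em Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. {\bf 117} (1983), 293--324.

\bibitem{Da2} M. Davis, {\em The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{DR} W. Dison, T. Riley, {\em Hydra groups}, Comment. Math. Helv. {\bf 88} (2013), 507--540.

\bibitem{Ep} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson, W. Thurston, {\em Word processing in groups}, Jones and Bartlett, 1992.

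\bibitem{FP} U. Frauenfelder, A. Pajitnov, {\em Finiteness of $\pi_1$-sensitive Hofer--Zehnder capacity and equivariant loop space homology}, J. Fixed Point Theory Appl. {\bf 19} (2017), 3--15.

\bibitem{Ge} S. Gersten, {\em Dehn functions and $l_1$-norms of finite presentations}, in Algorithms and classification in combinatorial group theory, MSRI Publ. {\bf 23}, Springer, 1992, 195--224.

\bibitem{Gr1} M. Gromov, {\em Hyperbolic manifolds, groups and actions}, in Riemann surfaces and related topics, Ann. of Math. Stud. {\bf 97}, Princeton University Press, 1981, 183--213.

\bibitem{Gr2} M. Gromov, {\em Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. {\bf 182}, Cambridge University Press, 1993.

\bibitem{HV} H. Hofer, C. Viterbo, {\em The Weinstein conjecture in cotangent bundles and related results}, Ann. Sc. Norm. Sup. Pisa {\bf 15} (1988), 411--445.

\bibitem{HZ} H. Hofer, E. Zehnder, {\em Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

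\bibitem{Na} A. Nabutovsky, {\em Fundamental group and contractible closed geodesics}, Comm. Pure Appl. Math. {\bf 49} (1996), 1257--1270.

\bibitem{SW} P. Salom\~ao, J. Weber, {\em An almost existence theorem for non-contractible periodic orbits in cotangent bundles}, arXiv:1302.7282.

\bibitem{St} M. Struwe, {\em Existence of periodic solutions of Hamiltonian systems on almost every energy surface}, Bol. Soc. Brasil. Mat. {\bf 20} (1990), 49--58.

\bibitem{Web} J. Weber, {\em Noncontractible periodic orbits in cotangent bundles and Floer homology}, Duke Math. J. {\bf 133} (2006), 527--568.

\bibitem{Wei} S. Weinberger, {\em Computers, rigidity, and moduli}, Princeton University Press, 2005.

\end{thebibliography}
\end{document}
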